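# The exact separability threshold for random quantum states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Trace out an $s$-dimensional environment from a uniformly random pure state on $\mathbb C^d\otimes\mathbb C^d\otimes\mathbb C^s$. Aubrun showed that the resulting state acquires a positive partial transpose at $s\sim4d^2$. Aubrun, Szarek and Ye showed that it becomes separable at a threshold between $cd^3$ and $Cd^3\log^2d$. We prove that this threshold is
$$s\sim \frac{d^3}{4E_4^2}=0.0776\ldots\,d^3,\qquad E_4^2=\min_{y>0}\Big(1+\frac4y\Big)\log(1+y).$$
We obtain the exact threshold for any fixed number of parties of comparable dimensions. We also determine the asymptotic volume radius of the separable states and of the positive maps, and the exponential rate of the separability probability below the threshold. Finally, we prove Aubrun's conjecture that the proportion of states with positive partial transpose is at most $e^{-cd^4}$.

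## 1. Introduction

Let $\mathbb C^n=\mathbb C^{d_1}\otimes\cdots\otimes\mathbb C^{d_k}$. For a tuple $x=(x_1,\dots,x_k)$ of unit vectors, put
$$\sigma_x=x_1x_1^*\otimes\cdots\otimes x_kx_k^* .$$
The convex hull $\mathcal S$ of the $\sigma_x$ is the set of (fully) *separable* states. It lies in the set $\mathcal D$ of all states. The *random induced state* $\rho_{n,s}$ is the partial trace over $\mathbb C^s$ of a uniformly random pure state on $\mathbb C^n\otimes\mathbb C^s$. For $s=n$ it is uniformly distributed on $\mathcal D$.

### Previous results

Życzkowski, Horodecki, Sanpera and Lewenstein [18] asked how likely a random state is to be separable. For $\mathbb C^d\otimes\mathbb C^d$ with $d$ large, the following is known.

* Hayden, Leung and Winter [11] showed that separability is typical for $s\ge Cd^4$.
* Aubrun and Szarek [2] showed that the volume radius of $\mathcal S$ has order $d^{-3/2}$.
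* Aubrun [1] showed that positivity of the partial transpose (PPT), a necessary condition for separability, has threshold $4d^2$.
* Aubrun, Szarek and Ye [3] proved that separability has a sharp threshold $s_0(d)$, with
$$cd^3\le s_0(d)\le Cd^3\log^2d .$$
For $k$ parties they located the threshold at $d^{2k-1}$, up to logarithmic factors.

To my knowledge the bounds of [3] are the best available, so even the order of the threshold was undetermined. We find its exact asymptotics.

### Results

Throughout, $k\ge2$ and $R\ge1$ are fixed, $d=\min_i d_i\to\infty$, and $\max_i d_i\le Rd$. Define
$$\Lambda^2=\inf_{y_1,\dots,y_k>0}\ 2\Big(1+\sum_{i=1}^k\frac2{y_i}\Big)\sum_{i=1}^k d_i\log(1+y_i),\qquad s_*=\frac{n^2}{\Lambda^2}.\tag{1}$$
We have $4d\le\Lambda^2\le Cd$. The lower bound follows from $(1+2/y)\log(1+y)\ge2$, and the upper bound from taking $y_i=1$.

If all $d_i=d$, the convexity of $u\mapsto\log(1+1/u)$ allows us to take the $y_i$ equal. Then
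$$s_*=\frac{d^{2k-1}}{2k\,E_{2k}^2},\qquad E_p^2=\min_{y>0}\Big(1+\frac py\Big)\log(1+y).$$
The number $E_p$ is the ground-state energy of the spherical pure $p$-spin glass [5, 7], although we do not use this fact. Numerically, $E_4=1.7940\ldots$

Let $\mathcal H$ be the real space of Hermitian $n\times n$ matrices, with inner product $\langle A,B\rangle=\operatorname{Tr}AB$ and norm $|\cdot|$. Let $\mathcal H_0$ be its traceless subspace, and put $K=\mathcal S-I/n\subset\mathcal H_0$. The gauge and the support function of $K$ are
$$\|A\|_K=\inf\{t>0:A\in tK\},\qquad h_K(A)=\max_{B\in K}\langle A,B\rangle .$$
The gauge is convex and positively homogeneous, but not even.

**Theorem 1 (threshold).** Fix $\varepsilon\in(0,1)$. There is $c=c(k,R,\varepsilon)>0$ such that, for large $d$:

(a) if $s\ge(1+\varepsilon)s_*$, then $\mathbf P(\rho_{n,s}\in\mathcal S)\ge1-e^{-cs}$;

(b) if $s\le(1-\varepsilon)s_*$, then $\mathbf P(\rho_{n,s}\in\mathcal S)\le e^{-cn^2}$.

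(c) Moreover, let $s/n\to\infty$ and $\Delta=\rho_{n,s}-I/n$. Then, in probability,
$$\sqrt{\frac s{s_*}}\;\|\Delta\|_K\to1\qquad\text{and}\qquad\sqrt{\frac s{s_*}}\;\frac{|\Delta|^2}{h_K(\Delta)}\to1 .$$

The first limit in (c) determines how much white noise destroys the entanglement of a random state. The second identifies an asymptotically optimal entanglement test. Every separable $\rho$ satisfies $\operatorname{Tr}\rho^2\le\max_x\operatorname{Tr}\rho\sigma_x$, that is, $|\Delta|^2\le h_K(\Delta)$. For $n\ll s\le(1-\varepsilon)s_*$, a random state violates this inequality with high probability.

Theorem 1 comes from a geometric fact: in most directions, $K$ is asymptotically a Euclidean ball. Write $\operatorname{vrad}$ for the radius of the Euclidean ball of equal volume, and $K^\circ$ for the polar of $K$.

**Theorem 2 (geometry).** Let $r=\Lambda/n$, and let $u$ be uniform on the unit sphere of $\mathcal H_0$. Then $h_K(u)/r$ and $r\|u\|_K$ tend to $1$ in probability, and their expectations tend to $1$. Moreover,
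$$\operatorname{vrad}(K)\sim r,\qquad\operatorname{vrad}(K^\circ)\sim1/r .$$

For $\mathbb C^d\otimes\mathbb C^d$ this gives $\operatorname{vrad}(\mathcal S)\sim2E_4\,d^{-3/2}$. The trace-one Choi matrices of positive maps on $d\times d$ matrices form the set $I/n-K^\circ/n$. Its volume radius is therefore asymptotic to $1/(2E_4\sqrt d)$.

**Theorem 3 (separability probability).** Uniformly for $n\le s\le s_*$,
$$\frac2{n^2}\log\mathbf P(\rho_{n,s}\in\mathcal S)=\log\frac s{s_*}+1-\frac s{s_*}-\kappa\Big(\frac sn\Big)+o(1),$$
where
$$\kappa(\alpha)=\frac32-\alpha-(\alpha-1)^2\log\Big(1-\frac1\alpha\Big)=\sum_{j\ge1}\frac{2\,\alpha^{-j}}{j(j+1)(j+2)},\qquad\kappa(1)=\frac12 .$$
In particular, for $\mathbb C^d\otimes\mathbb C^d$,
$$\frac{\operatorname{vol}\mathcal S}{\operatorname{vol}\mathcal D}=\Big(\frac{2e^{1/4}E_4+o(1)}{\sqrt d}\Big)^{d^4}.$$

The last result has a separate, short proof.

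**Theorem 4 (Aubrun's conjecture).** Fix $0<\alpha<4$. For large $d$, the state $\rho_{d^2,\lfloor\alpha d^2\rfloor}$ on $\mathbb C^d\otimes\mathbb C^d$ is PPT with probability at most $e^{-c(\alpha)d^4}$, where $c(\alpha)>0$.

The bound proved in [1] is $Ce^{-cd^2}$. The case $\alpha=1$ of Theorem 4 is the conjecture that closes [1], and the general case is conjectured in [4]. For $\alpha=1$, a lower bound $e^{-Cd^4}$ is given in [2].

### Method

The main task is to produce separable decompositions all the way up to the boundary of $K$. Given a Gaussian matrix $G$, we average $\sigma_x$ over the approximate critical points of $x\mapsto\langle G,\sigma_x\rangle$ whose value is close to $\Lambda$. This average is separable by construction. A second moment computation shows that its traceless part is nearly proportional to $G$. We then show that the error is negligible in the gauge of $K$, which is a stronger requirement than being negligible in Euclidean norm.

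The second moment computation is inspired by Subag's work on critical points of spherical spin glasses [15]. We use a Gaussian weight in place of an exact count, so no Hessian determinants appear. The connection between spin glasses and injective norms of random tensors is developed in [6, 8, 14]. Those papers study maxima, the analogue of $h_K$. The main new step here is the sharp upper bound on the dual quantity $\|\cdot\|_K$, in Proposition 10. The passage from Gaussian matrices to induced states is due to [3].

## 2. Notation and quoted results

Constants $c,C>0$ may depend on the fixed parameters. We write $dx$ for the uniform probability measure on the product of unit spheres. The matrix $G$ is a standard Gaussian vector in $\mathcal H$, and $G_0$ is its projection onto $\mathcal H_0$.

For two tuples $x,x'$, put
$$q_i=|x_i^*x_i'|^2,\qquad q=\prod_iq_i=\langle\sigma_x,\sigma_{x'}\rangle .$$
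Under $dx\,dx'$ the $q_i$ are independent, with densities $(d_i-1)(1-q_i)^{d_i-2}$ on $[0,1]$.

We use the inequalities of Slepian and Urysohn, Gaussian and spherical concentration, standard norm bounds for Gaussian matrices, and Hermite expansions. We also use the following four results.

**(Q1)** (Gurvits–Barnum [10].) On a system of $j\ge2$ parties, if $A$ is Hermitian and $|A|\le2^{1-j/2}$, then $I+A$ is a positive multiple of a separable state.

**(Q2)** ([3, Proposition 3.1].) As $n\to\infty$ and $s/n\to\infty$,
$$\mathbf E\|\rho_{n,s}-I/n\|_{K'}=(1+o(1))\,\frac{\mathbf E\|G_0\|_{K'}}{n\sqrt s},$$
uniformly over convex bodies $K'\subset\mathcal H_0$ with $0$ in their interior.

**(Q3)** (Matrix Gaussian series [16, Theorem 4.1.1].) Let $B$ be a real $N\times N$ matrix with centred, jointly Gaussian entries. Then $\mathbf E\|B\|_{\rm op}\le\sqrt{2v\log(2N)}$, where $v=\max(\|\mathbf EBB^T\|_{\rm op},\|\mathbf EB^TB\|_{\rm op})$.

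**(Q4)** (See [17].) We have $\mathbf E\operatorname{Tr}\rho_{n,s}^2=(n+s)/(ns+1)$. For $s\ge n$, the density of $\rho_{n,s}$ with respect to Euclidean volume on $\mathcal D$ is $\det(n\rho)^{s-n}/Z_s$, where
$$Z_s=\int_{\mathcal D}\det(n\rho)^{s-n}d\rho=n^{n(s-n)+1/2}\,(2\pi)^{n(n-1)/2}\,\frac{\prod_{j=0}^{n-1}\Gamma(s-j)}{\Gamma(ns)} .$$
This integral formula holds for all real $s\ge n$.

For $S\subset[k]$, let $\mathcal H_S$ be the span of the tensors $A_1\otimes\cdots\otimes A_k$ with $A_i$ traceless Hermitian for $i\in S$ and $A_i=I$ for $i\notin S$. Let $P_S$ be the orthogonal projection onto $\mathcal H_S$, and put $n_S=\prod_{i\in S}d_i$. Then $\mathcal H_0=\bigoplus_{S\ne\emptyset}\mathcal H_S$, and
$$\|A\|_K\le2^k\sqrt{n\,n_S}\;|A|\qquad(A\in\mathcal H_S,\ S\neq\emptyset).\tag{2}$$
To see this, write $A=A_S\otimes(n_S/n)I$, so that $|A|=\sqrt{n_S/n}\,|A_S|$. If $|A_S|\le2^{-k}/n_S$, then $I/n_S+A_S$ is a separable state. This is (Q1) when $|S|\ge2$, and it is trivial when $|S|=1$. Tensoring with the maximally mixed state on the other factors gives $A\in K$, and (2) follows.

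## 3. The support function

This bound combines Gaussian comparison with an exponential moment, a device used for related models by Stojnic [14].

**Proposition 5.** $\mathbf E\,h_K(G_0)\le\Lambda$.

*Proof.* Put $H=\max_x\langle G,\sigma_x\rangle$. Since $h_K(G_0)=H-\operatorname{Tr}G/n$, it suffices to bound $\mathbf EH$.

Let $\xi_0$ be a standard real Gaussian, and let $\xi_i$ be a standard Gaussian vector in $\mathbb R^{2d_i}=\mathbb C^{d_i}$. Take these independent of each other and of $G$. Consider the processes
$$A_x=\langle G,\sigma_x\rangle+\sqrt{2k-1}\,\xi_0,\qquad B_x=\sqrt2\sum_{i=1}^k\operatorname{Re}(\xi_i^*x_i).$$
Both have variance $2k$. Since $\prod q_i\ge1-\sum(1-q_i)$,
$$\mathbf EA_xA_{x'}=q+2k-1\ge\sum_i(1+q_i)\ge2\sum_i\sqrt{q_i}\ge\mathbf EB_xB_{x'} .$$
By Slepian's inequality, $\max A_x$ is stochastically dominated by $\max B_x=\sqrt2\sum_{i\ge1}|\xi_i|$. With Jensen's inequality this gives, for $\beta>0$,
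$$\exp\Big(\beta\,\mathbf EH+\frac{2k-1}2\beta^2\Big)\le\prod_{i=1}^k\mathbf Ee^{\sqrt2\beta|\xi_i|}.$$
For $y_i>0$ we have $\sqrt2\beta|\xi_i|\le\frac{y_i}{2(1+y_i)}|\xi_i|^2+\beta^2(1+1/y_i)$. So the $i$-th factor is at most $(1+y_i)^{d_i}e^{\beta^2(1+1/y_i)}$. Therefore
$$\mathbf EH\le\frac\beta2\Big(1+\sum_i\frac2{y_i}\Big)+\frac1\beta\sum_id_i\log(1+y_i).$$
Optimizing over $\beta$ and the $y_i$ gives $\Lambda$. ∎

## 4. A random mixture of product states

Fix $z\in(0,1)$. In Sections 4 and 5 the constants may depend on $z$. We let $d\to\infty$ first and $z\to1$ afterwards.

### 4.1 The weights

For $u\in\mathbb C^{d_i}$ with $x_i^*u=0$, put $\tau_u=(ux_i^*+x_iu^*)/\sqrt2$. The map $u\mapsto\tau_u$ is a real-linear isometry, and $\tau_u\perp x_ix_i^*$. Let $\sigma_x^{i,u}$ be $\sigma_x$ with its $i$-th factor replaced by $\tau_u$.

Let $T_x$ be the real span of $\sigma_x$ and all the $\sigma_x^{i,u}$. Its dimension is $m=1+2\sum(d_i-1)$. Let $\Pi_x$ be the orthogonal projection onto $T_x$. Thus $\Pi_xG$ records the value and the gradient of $\langle G,\sigma_x\rangle$ at $x$. Define
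$$L_x(G)=(1-z)^{-m/2}\exp\Big(\frac{z\Lambda^2}2-\frac z{2(1-z)}\,|\Pi_xG-\Lambda\sigma_x|^2\Big),$$
$$F(G)=\int L_x(G)\,(\sigma_x-I/n)\,dx .$$
In each fixed dimension these functions are bounded.

The weight has a probabilistic meaning. Let $J_x:\mathcal H\to\mathbb R^m$ give the coordinates along an orthonormal basis of $T_x$ that starts with $\sigma_x$, and write $e_0=J_x\sigma_x$. Let $\xi$ be an independent standard Gaussian vector in $\mathbb R^m$, and put
$$Y=\sqrt z\,J_xG+\sqrt{1-z}\,\xi,\qquad\omega=\sqrt z\,\Lambda e_0 .$$
Then $Y$ is standard Gaussian. The weight $L_x(G)$ is the conditional density of $Y$ at $\omega$ given $G$, divided by the density of $Y$ at $\omega$. By Bayes' formula,
$$\mathbf EL_x=1,\qquad\mathbf E[L_xG]=\mathbf E[G\mid Y=\omega]=z\Lambda\sigma_x .\tag{3}$$
Since $L_x\ge0$ and $\sigma_x-I/n\in K$, we get
$$\mathbf E\|F(G)\|_K\le\int\mathbf EL_x\,dx=1 .\tag{4}$$

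For a square-integrable function $f$ of $G$, let $f^{(j)}$ be its component of degree $j$ in the Hermite expansion. Put $f^{(\ge j)}=\sum_{l\ge j}f^{(l)}$. By (3),
$$L_x^{(0)}=1,\qquad L_x^{(1)}=z\Lambda\langle G,\sigma_x\rangle .\tag{5}$$
To control the higher components, set
$$\psi_j=\mathbf E\big[L_x^{(j)}L_{x'}^{(j)}\big],\qquad\Psi(\zeta)=\sum_{j\ge0}\psi_j\zeta^j\quad(|\zeta|\le1).$$
These quantities depend on $(x,x')$. Discarding a null set, we assume $0<q_i<1$ for all $i$.

### 4.2 The two-point function

**Lemma 6.** Put $b_i=\sqrt{2(1-q_i)/q_i}$ and $b=(1,b_1,\dots,b_k)^T$. Define
$$M_0=q\Big(bb^T-\operatorname{diag}\big(0,\tfrac1{q_1},\dots,\tfrac1{q_k}\big)\Big),\qquad M=M_0\oplus\bigoplus_{i=1}^k\Big[\Big(-\frac q{q_i}\Big)\oplus\frac q{\sqrt{q_i}}\,I_{2(d_i-2)}\Big].$$
Then $\|M\|_{\rm op}\le1$, and with $a=z\zeta$,
$$\Psi(\zeta)=\det(I-a^2M^2)^{-1/2}\exp\Big(z\Lambda^2\big[1-e_0^T(I+aM)^{-1}e_0\big]\Big).\tag{6}$$

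*Proof.* The weight $L_{x'}$ does not depend on the phases of the $x_i'$. So we may write $x_i'=\sqrt{q_i}\,x_i+\sqrt{1-q_i}\,f_i$ with a unit vector $f_i\perp x_i$. Let $U_i$ be the self-adjoint unitary given by
$$U_ix_i=x_i',\qquad U_if_i=\sqrt{1-q_i}\,x_i-\sqrt{q_i}\,f_i,\qquad U_i=I\ \text{ on }\{x_i,f_i\}^\perp .$$
For $u,v\perp x_i$, direct multiplication gives
$$\langle\tau_u,U_ix_ix_i^*U_i\rangle=\sqrt{2q_i}\,\operatorname{Re}(x_i'^*u),$$
$$\langle\tau_u,U_i\tau_vU_i\rangle=\operatorname{Re}\big[(x_i'^*u)(x_i'^*v)\big]+\sqrt{q_i}\,\operatorname{Re}(v^*U_iu).$$
Consider the orthonormal family consisting of $x_ix_i^*$, $\tau_{f_i}$, $\tau_{\sqrt{-1}f_i}$, and the $\tau_u$ with $u$ in a real orthonormal basis of $\{x_i,f_i\}^\perp$. On this family the form $\langle A,U_iBU_i\rangle$ has matrix
$$\begin{pmatrix}q_i&\sqrt{2q_i(1-q_i)}\\ \sqrt{2q_i(1-q_i)}&1-2q_i\end{pmatrix}\oplus(-1)\oplus\sqrt{q_i}\,I_{2(d_i-2)} .$$

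Use the corresponding basis of $T_x$, listing $\sigma_x,\sigma_x^{1,f_1},\dots,\sigma_x^{k,f_k}$ first. For $T_{x'}$, use the conjugate of this basis by $U_1\otimes\cdots\otimes U_k$. Multiplying the entries above over the $k$ factors gives $J_xJ_{x'}^T=M$. In particular $\|M\|_{\rm op}\le1$.

Let $\zeta\in[0,1]$, and let $G'=\zeta G+\sqrt{1-\zeta^2}\,G''$, where $G''$ is an independent copy of $G$. Mehler's formula gives $\Psi(\zeta)=\mathbf E[L_x(G)L_{x'}(G')]$. Put $Y'=\sqrt z\,J_{x'}G'+\sqrt{1-z}\,\xi'$, with a new independent noise $\xi'$. Then $\Psi(\zeta)$ is the density of $(Y,Y')$ at $(\omega,\omega)$, divided by the square of the density of $Y$ at $\omega$.

The covariance of $(Y,Y')$ is $\begin{pmatrix}I&aM\\aM&I\end{pmatrix}$. It acts as $I+aM$ on vectors of the form $(v,v)$, and as $I-aM$ on vectors of the form $(v,-v)$. This gives (6) for $\zeta\in[0,1]$. Analyticity extends it to the disc. ∎

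The next lemma shows that the second moment stays under control up to exactly the constant $\Lambda$ of Proposition 5.

**Lemma 7.** If $(1-z)d\ge2$, then
$$\Psi(1)\prod_i(1-q_i)^{d_i-2}\le C\prod_i\big(1+(1-z^2)q_i\big)^{2-(1-z)d_i}.$$

*Proof.* Put $w=zq$, so that $0<w\le zq_i$ for every $i$. Define $y_i$ by
$$1+y_i=\frac{1-w^2/q_i}{1-q_i}.$$
Then
$$y_i=\frac{q_i^2-w^2}{q_i(1-q_i)}\ge(1-z^2)q_i .\tag{7}$$

*The determinant.* Apart from the eigenvalues $q/\sqrt{q_i}$, each of multiplicity $2(d_i-2)$, the matrix $M$ has $2k+1$ eigenvalues. They lie in $[-1,1]$. Hence
$$\det(I-z^2M^2)^{-1/2}\prod_i(1-q_i)^{d_i-2}\le(1-z^2)^{-k-1/2}\prod_i(1+y_i)^{2-d_i}.\tag{8}$$

*The exponent.* Let $\gamma=1-e_0^T(I+zM)^{-1}e_0$. We have
$$I+zM_0=\operatorname{diag}(1,1-w/q_1,\dots,1-w/q_k)+w\,bb^T .$$
The Sherman–Morrison formula gives
$$\frac1\gamma=\frac1w+1+2\sum_i\frac{1-q_i}{q_i-w}.$$
By (7), $\dfrac4{y_i}=\dfrac{2(1-q_i)}{q_i-w}+\dfrac{2(1-q_i)}{q_i+w}$. Therefore
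$$\frac1\gamma-2\Big(1+\sum_i\frac2{y_i}\Big)=\frac{1-w}w-2\sum_i\frac{1-q_i}{q_i+w}.\tag{9}$$

We claim that (9) is nonnegative. Let $T=\log(1/w)$ and $\varphi(t)=(1-e^{-t})/(e^{-t}+w)$. Then $\varphi(0)=0$, $\varphi(T)=(1-w)/(2w)$, and
$$\varphi''(t)=\frac{(1+w)e^{-t}(e^{-t}-w)}{(e^{-t}+w)^3}\ge0\qquad(0\le t\le T).$$
The numbers $t_i=\log(1/q_i)$ are positive and satisfy $\sum t_i\le T$. By convexity,
$$\sum_i\varphi(t_i)\le\sum_i\frac{t_i}T\,\varphi(T)\le\varphi(T),$$
which is the claim.

Now use these $y_i$ in the infimum (1). The claim gives
$$\Lambda^2\gamma\le\sum_id_i\log(1+y_i).$$
So the exponential factor in $\Psi(1)$ is at most $\prod(1+y_i)^{zd_i}$. Combining this with (8) and (7) proves the lemma. ∎

### 4.3 The nonlinear part of $F$ is small

Put $\ell=(\log d)^2$.

**Lemma 8.** For $j\in\{2,3\}$, nonempty $S\subset[k]$, and large $d$,
$$\mathbf E\big|P_SF^{(\ge j)}\big|^2\le C\,\ell^{4k}\,n^{-1}d^{-j(k-1)}.$$

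*Proof.* Write $\psi_{\ge j}=\sum_{l\ge j}\psi_l$. By Fubini's theorem,
$$\mathbf E\big|P_SF^{(\ge j)}\big|^2=\iint\langle P_S\sigma_x,P_S\sigma_{x'}\rangle\,\psi_{\ge j}\,dx\,dx',\tag{10}$$
and
$$\langle P_S\sigma_x,P_S\sigma_{x'}\rangle=\frac1n\prod_{i\in S}(d_iq_i-1).\tag{11}$$
Let $\eta=\ell/d$. We split the integral into two regions.

*Region 1: some $q_i>\eta$.* This region has measure at most $k(1-\eta)^{d-1}\le e^{-c\ell}$. By Lemma 7 and the formula for the densities of the $q_i$, the integral of $\Psi(1)\ge0$ over the region is at most
$$Cn\big(1+(1-z^2)\eta\big)^{2-(1-z)d}\le e^{-c\ell}.$$
Expanding (6) gives
$$\psi_0=1,\qquad\psi_1=z^2\Lambda^2q,\qquad\psi_2=\tfrac12\psi_1^2+\tfrac12z^2\operatorname{Tr}M^2-z^3\Lambda^2|Me_0|^2 .$$
All three are $O(d^2)$, so $|\psi_{\ge j}|\le\Psi(1)+Cd^2$. The inner product (11) has modulus at most $1$. Region 1 therefore contributes at most $Cd^2e^{-c\ell}$, which decays faster than any power of $d$.

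*Region 2: all $q_i\le\eta$.* The explicit form of $M$ gives
$$e_0^TMe_0\le\eta^k,\qquad|Me_0|^2\le C\eta^{2k-1},$$
$$\|M\|_{\rm op}\le C\eta^{k-1},\qquad\operatorname{Tr}M^2\le C\big(\eta^{2k-2}+d\eta^{2k-1}\big).$$
Put $\varrho=1/(\ell\eta^{k-1})=d^{k-1}/\ell^k$. Since $k\ge2$, we have $\varrho\to\infty$.

For complex $a$ with $|a|\le\varrho$, we have $\|aM\|_{\rm op}\le C/\ell\le1/2$. So the right side of (6) is analytic in a neighbourhood of the disc $|\zeta|\le\varrho$. Its logarithm is
$$-\tfrac12\operatorname{Tr}\log(I-a^2M^2)+z\Lambda^2\Big(a\,e_0^TMe_0-a^2\,e_0^TM(I+aM)^{-1}Me_0\Big).$$
Since $\Lambda^2\le Cd$ and $d\eta=\ell$, the modulus of this logarithm is at most
$$C\Big(\frac{1+\ell}{\ell^2}+1+\frac1\ell\Big)\le C .$$
Cauchy's estimates give $|\psi_l|\le C\varrho^{-l}$ for all $l$, and hence $|\psi_{\ge j}|\le C\varrho^{-j}$. In this region (11) has modulus at most $C\ell^k/n$. So Region 2 contributes at most $C\ell^kn^{-1}\varrho^{-j}$ to (10). This proves the lemma. ∎

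## 5. The gauge

Let $V=\mathcal H_{[k]}$ and $N=\dim V=\prod(d_i^2-1)\sim n^2$. Let $g=P_{[k]}G$, a standard Gaussian vector in $V$.

The group $\mathcal U=U(d_1)\times\cdots\times U(d_k)$ acts orthogonally on $\mathcal H$ by conjugation and preserves each $\mathcal H_S$. Its action on $V$ is irreducible. Indeed, the complexification of $V$ is the outer tensor product of the irreducible representations of the $U(d_i)$ on traceless matrices.

Inequality (2) and Lemma 8 will handle every error term except one. When $k=2$, they are too weak for the quadratic term in $V$. For that term we use symmetry, together with a decoupling step as in the Maurey–Pisier inequality [13].

**Lemma 9.** Let $B:V\times V\to V$ be symmetric, bilinear and $\mathcal U$-equivariant. Let $Q=B(g,g)-\mathbf EB(g,g)$. Then
$$\mathbf E\|{-Q}\|_K\le2\sqrt{\frac{\log(2N)\;\mathbf E|Q|^2}N}\;\mathbf E\|g\|_K .$$

*Proof.* Let $g'$ be an independent copy of $g$. We have $B(g',g')-B(g,g)=B(g'+g,g'-g)$, and the vectors $(g'\pm g)/\sqrt2$ are independent standard Gaussians. By Jensen's inequality,
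$$\mathbf E\|{-Q}\|_K\le\mathbf E\|B(g',g')-B(g,g)\|_K=2\,\mathbf E\|B_gg'\|_K,$$
where $B_g=B(g,\cdot)$.

Every linear map $A$ on $V$ satisfies $\mathbf E\|Ag'\|_K\le\|A\|_{\rm op}\,\mathbf E\|g'\|_K$. Indeed, suppose $\|A\|_{\rm op}\le1$, and let $g''$ be a further independent copy. Then $Ag'+(I-AA^T)^{1/2}g''$ is standard Gaussian, and Jensen's inequality in $g''$ gives the bound. Conditioning on $g$, we obtain
$$\mathbf E\|{-Q}\|_K\le2\,\mathbf E\|B_g\|_{\rm op}\;\mathbf E\|g\|_K .$$

The symmetric operators $\mathbf EB_gB_g^T$ and $\mathbf EB_g^TB_g$ commute with $\mathcal U$, so they are scalar. For an orthonormal basis $(v_a)$ of $V$, both have trace $\sum_{a,b}|B(v_a,v_b)|^2=\frac12\mathbf E|Q|^2$. Now apply (Q3) with $v=\mathbf E|Q|^2/(2N)$. ∎

**Proposition 10.** $\mathbf E\|G_0\|_K\le(1+o(1))\,n^2/\Lambda$.

*Proof.* Let $\bar F=\mathbf E[F(G)\mid g]$. By (4) and Jensen's inequality, $\mathbf E\|\bar F\|_K\le1$. Conditioning on $g$ contracts $L^2$ norms and commutes with the Hermite projections. So Lemma 8 also holds for $\bar F$.

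By (5), $\bar F^{(0)}=0$. For a traceless $d_i\times d_i$ matrix $A$,
$$\int(x_i^*Ax_i)\,x_ix_i^*\,dx_i=\frac A{d_i(d_i+1)}.$$
Together with (5) and $\int\langle g,\sigma_x\rangle\,dx=0$, this gives
$$\bar F^{(1)}=tg,\qquad t=\frac{z\Lambda}{\prod_id_i(d_i+1)}\sim\frac{z\Lambda}{n^2}.$$
We can therefore write $\bar F=tg+Q+\mathcal E$, where
$$Q=P_{[k]}\bar F^{(2)},\qquad\mathcal E=P_{[k]}\bar F^{(\ge3)}+\sum_{\emptyset\ne S\subsetneq[k]}P_S\bar F^{(\ge2)} .$$

*The term $\mathcal E$.* We have $n\le Cd^k$, and $n_S\le Cd^{k-1}$ for proper subsets $S$. By (2) and Lemma 8,
$$\mathbf E\|{-\mathcal E}\|_K\le C\ell^{2k}\big(d^{(3-2k)/2}+d^{(1-k)/2}\big)=o(1).$$

*The term $Q$.* The function $F$ is $\mathcal U$-equivariant by construction. Hence so are $\bar F$ and its Hermite components, and $Q$ has the form required by Lemma 9. By Lemma 8,
$$\frac{\mathbf E|Q|^2}{Nt^2}\le C\,\frac{\ell^{4k}\,n^{-1}d^{-2(k-1)}}{d/n^2}\le C\ell^{4k}d^{1-k}.$$
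Since $\log(2N)\le C\log d$, Lemma 9 gives $\mathbf E\|{-Q}\|_K\le o(1)\,t\,\mathbf E\|g\|_K$.

*Conclusion.* Apply the triangle inequality to $tg=\bar F-Q-\mathcal E$:
$$t\,\mathbf E\|g\|_K\le1+o(1)\,t\,\mathbf E\|g\|_K+o(1).$$
The left side is finite by (2). So $\mathbf E\|g\|_K\le(1+o(1))\,n^2/(z\Lambda)$.

Finally, $\mathbf E|P_SG|\le n_S$, so (2) gives
$$\mathbf E\|G_0-g\|_K\le C\sum_{\emptyset\ne S\subsetneq[k]}n^{1/2}n_S^{3/2}\le Cn^2d^{-3/2}=o(n^2/\Lambda).$$
Thus $\limsup\Lambda n^{-2}\,\mathbf E\|G_0\|_K\le1/z$. Letting $z\to1$ completes the proof. ∎

## 6. Proofs of Theorems 1–3

Every $A\in\mathcal H_0$ satisfies
$$|A|^2\le h_K(A)\,\|A\|_K .\tag{12}$$
We use the following observation twice.

**Observation.** Let $a,b,e\ge0$ be sequences of random variables with $ab\ge e^2$. Suppose that $e\to1$ in $L^1$ and that $\mathbf Ea,\mathbf Eb\le1+o(1)$. Then $a,b\to1$ in probability, and $\mathbf Ea,\mathbf Eb\to1$.

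Indeed, $a+b-2e=(\sqrt a-\sqrt b)^2+2(\sqrt{ab}-e)$ is a sum of two nonnegative terms, and its mean is $o(1)$. This gives convergence in probability. Fatou's lemma then gives convergence of the means.

### Proof of Theorem 2

The direction and the length of $G_0$ are independent, and $\mathbf E|G_0|\sim n$. So Propositions 5 and 10 give
$$\mathbf Eh_K(u)\le(1+o(1))\,r,\qquad\mathbf E\|u\|_K\le(1+o(1))/r .$$
By (12), the Observation applies with $a=h_K(u)/r$, $b=r\|u\|_K$ and $e=1$. This proves the first assertion.

For the volume, we have
$$\frac1{\mathbf E\|u\|_K}\le\operatorname{vrad}(K)\le\mathbf Eh_K(u).$$
The left inequality follows from polar coordinates and Jensen's inequality. The right one is Urysohn's inequality. The same inequalities hold for $K^\circ$, with $h_K$ and $\|\cdot\|_K$ exchanged. ∎

### Proof of Theorem 3

Note that $s_*\le n^2$, and that $s_*/n=n/\Lambda^2\to\infty$. For real $s\in[n,s_*]$, Stirling's formula gives
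$$\sum_{j=0}^{n-1}\log\Gamma(s-j)=\int_{s-n}^s(v\log v-v)\,dv+O(n\log n),$$
$$\log\Gamma(ns)=ns\log(ns)-ns+O(\log n).$$
Substituting these in (Q4), we get, uniformly in $s$,
$$\frac2{n^2}\log Z_s=\log\frac{2\pi}{n^2s}+\kappa(s/n)+o(1).\tag{13}$$
Since $r^2=1/s_*$, Theorem 2 and the formula for the volume of a ball give
$$\frac2{n^2}\log\operatorname{vol}\mathcal S=\log\frac{2\pi}{n^2s_*}+1+o(1).\tag{14}$$

Let $A_s$ be the average of $\det(n\rho)^{s-n}$ over $\mathcal S$. Then $\mathbf P(\rho_{n,s}\in\mathcal S)=A_s\operatorname{vol}(\mathcal S)/Z_s$. By (13) and (14), it remains to show that
$$\frac2{n^2}\log A_s=-\frac s{s_*}+o(1).\tag{15}$$

*Upper bound.* Put $\vartheta=(s-n)/(s_*-n)\in[0,1]$, so that $\vartheta=s/s_*+o(1)$. By Jensen's inequality,
$$A_s\le A_{s_*}^\vartheta\le\big(Z_{s_*}/\operatorname{vol}\mathcal S\big)^\vartheta .$$
Since $\kappa(s_*/n)\to0$, formulas (13) and (14) give $Z_{s_*}/\operatorname{vol}\mathcal S=e^{-n^2/2+o(n^2)}$. This is the upper bound in (15).

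*Lower bound.* Fix $\delta>0$. Let $\Theta$ be the set of unit vectors $u\in\mathcal H_0$ with $r\|u\|_K\le1+\delta$ and $\|u\|_{\rm op}\le C/\sqrt n$. By Theorem 2 and the standard bound on $\|G_0\|_{\rm op}$, this set has measure at least $1/2$ for large $d$. The set
$$\{I/n+\tau u:\ u\in\Theta,\ 0\le\tau\le r/(1+\delta)\}$$
is contained in $\mathcal S$. By Theorem 2, it fills a fraction at least $e^{-(\delta+o(1))n^2}$ of the volume of $\mathcal S$.

On this set, $n\rho=I+A$ with $\operatorname{Tr}A=0$, $|A|\le\Lambda$ and $\|A\|_{\rm op}\le C\Lambda/\sqrt n=o(1)$. Hence $\log\det(n\rho)\ge-(\frac12+o(1))\Lambda^2$. Since $s\Lambda^2=n^2s/s_*$, we obtain
$$\frac2{n^2}\log A_s\ge-\frac s{s_*}-2\delta-o(1).$$
Letting $\delta\to0$ proves (15). ∎

### Proof of Theorem 1

**(c)** Put
$$a=\sqrt{ss_*}\,h_K(\Delta),\qquad b=\sqrt{s/s_*}\,\|\Delta\|_K,\qquad e=\sqrt s\,|\Delta| .$$
Apply (Q2) to $K^\circ$, to $K$ and to the Euclidean ball. With Propositions 5 and 10, this gives $\mathbf Ea,\mathbf Eb\le1+o(1)$ and $\mathbf Ee\to1$. By (Q4),
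$$\mathbf Ee^2=\frac{s(n^2-1)}{n(ns+1)}\le1,$$
so $e\to1$ in $L^2$. By (12) and the Observation, $b\to1$ and $e^2/a\to1$ in probability. These are the two claims.

**(a)** We use the concentration argument of [3]. Write $\rho_{n,s}=XX^*$, where $X$ is uniform on the Euclidean unit sphere of $\mathbb C^{n\times s}$. Since $s\ge n$, the set $\{\|X\|_{\rm op}\le C/\sqrt n\}$ has probability at least $1-Ce^{-cs}$.

By (2), the gauge is $Cn$-Lipschitz on $\mathcal H_0$. So $f(X)=\|XX^*-I/n\|_K$ is $C\sqrt n$-Lipschitz on the set above. Extend this restriction to a Lipschitz function on the sphere and apply Lévy's lemma, as in [3, Lemma 2.2]. We get
$$\mathbf P\big(|f-\operatorname{med}f|>\delta\big)\le Ce^{-cs}+Ce^{-cs\delta^2}.$$
If $s\ge(1+\varepsilon)s_*$, then $s/n\to\infty$, and (c) gives $\operatorname{med}f\le(1+\varepsilon)^{-1/2}+o(1)$. The state is separable exactly when $f\le1$, so (a) follows.

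**(b)** For $n\le s\le(1-\varepsilon)s_*$, apply Theorem 3. We have $\kappa\ge0$, and $\log\theta+1-\theta\le-\varepsilon^2/2$ for $0<\theta\le1-\varepsilon$.

For $n/2\le s<n$, compress the first tensor factor to a subspace of dimension $\lfloor d_1/2\rfloor$ and renormalize, as in [1, 3]. This preserves separability. It produces a state with the law of $\rho_{n',s}$, where $n/3\le n'\le n/2$. Thus $n'\le s\le3n'$, and the previous case applies to the smaller system, with $3R$ in place of $R$.

For $s<n/2$, the range of $\rho_{n,s}$ is a uniformly random $s$-dimensional subspace. Product vectors form a projective variety of dimension $\sum(d_i-1)$, which is less than $n-s$ for large $d$. So the range almost surely contains no nonzero product vector, and the state is not separable. ∎

## 7. Proof of Theorem 4

Let $n=d^2$ and $s=\lfloor\alpha n\rfloor$. Constants may depend on $\alpha$. Let $X$ be an $n\times s$ matrix of independent standard complex Gaussians, and put $W(X)=XX^*/s$. Then $W/\operatorname{Tr}W$ has the law of $\rho_{n,s}$.

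The partial transpose $A\mapsto A^\Gamma$ is a self-adjoint isometry of $\mathcal H$. Write $A_-\ge0$ for the negative part of $A$. It is the nearest point to $-A$ in the positive semidefinite cone, so $A\mapsto A_-$ is $1$-Lipschitz.

We show that a typical $X$ is at distance at least $cn$ from every $X'$ with $W(X')^\Gamma\ge0$.

**Step 1: a witness of bounded operator norm.** The convex set $\Omega=\{\|X\|_{\rm op}\le4\sqrt n\}$ has probability tending to $1$. Let $\pi$ be the nearest-point projection onto $\Omega$, and set
$$B(X)=\Big[\big(W(\pi X)^\Gamma\big)_-\Big]^\Gamma .$$
The map $\pi$ is $1$-Lipschitz, and $W$ is $(8\sqrt n/s)$-Lipschitz on $\Omega$. So $B$ is $(C/\sqrt n)$-Lipschitz.

Partial transposition turns conjugation by $U_1\otimes U_2$ into conjugation by $U_1\otimes\overline{U_2}$. Hence $B(UX)=UB(X)U^*$ for every unitary $U=U_1\otimes U_2$. It follows that $\mathbf EB=\beta I$ for some scalar $\beta$, and
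$$|\beta|\le\mathbf E|B|/\sqrt n\le16n/s\le C .$$
For each unit vector $v\in\mathbb C^n$, Gaussian concentration gives
$$\mathbf P(|v^*Bv-\beta|>t)\le2e^{-cnt^2}.$$
Take a union bound over a $\frac14$-net of the unit sphere with at most $9^{2n}$ points. It shows that $\|B\|_{\rm op}\le C_1$ with probability tending to $1$.

**Step 2: the witness is violated by order $n$.** By [1, Theorem 1], the empirical spectral distribution of $W^\Gamma$ converges in probability to the semicircle law on $[1-2/\sqrt\alpha,\,1+2/\sqrt\alpha]$. Since $\alpha<4$, this law gives positive mass to the negative half-line. Hence $|(W^\Gamma)_-|^2\ge c_1n$ with probability tending to $1$.

**Step 3: isoperimetry.** Let $\mathcal A$ be the set of $X\in\Omega$ that satisfy the conclusions of Steps 1 and 2. Then $\mathbf P(\mathcal A)\ge1/2$ for large $d$.

Let $X\in\mathcal A$, and let $X'$ satisfy $W(X')^\Gamma\ge0$. Then
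$$\langle W(X),B(X)\rangle=-|(W(X)^\Gamma)_-|^2\le-c_1n,\qquad\langle W(X'),B(X)\rangle\ge0 .$$
Put $\delta=|X-X'|$, and write $\|\cdot\|_1$ for the trace norm. Since $|X|\le4n$,
$$c_1n\le C_1\|W(X')-W(X)\|_1\le C_1\,\frac{\delta(8n+\delta)}s .$$
This forces $\delta\ge c_2n$. By the Gaussian isoperimetric inequality,
$$\mathbf P(W^\Gamma\ge0)\le\mathbf P\big(\operatorname{dist}(X,\mathcal A)\ge c_2n\big)\le e^{-c_2^2n^2}.\qquad∎$$

For $\alpha=1$ and each fixed $d\ge2$, the PPT probability is less than $1$. After decreasing the constant, the bound $e^{-cd^4}$ therefore holds for all $d\ge2$, as conjectured in [1].

## 8. Remarks

Testing a random state against itself, as in Theorem 1(c), was used by Lancien [12] to bound thresholds for extendibility. What is new here is that this test is asymptotically exact for separability. Deviation bounds for the PPT property in unbalanced dimensions were obtained by Fukuda and Śniady [9].

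Theorems 1–3 assume a fixed number of parties with comparable dimensions. Both assumptions are used in Lemma 8 and Proposition 10. Very unbalanced systems and systems of many qubits are not covered.
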